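\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{natbib}
\usepackage[colorlinks,citecolor=blue,urlcolor=blue]{hyperref}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{{\rm E}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ii}{{\rm i}}
\newcommand{\G}{\mathcal G}
\newcommand{\x}{{\bf x}}

\begin{document}

\begin{center}
{\large\bf MINIMAX ESTIMATION OF THE SPECTRUM\\[2pt]
OF A LARGE DIMENSIONAL COVARIANCE MATRIX}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{quotation}
\noindent{\it Abstract:}
We determine, up to constant factors, the minimax Wasserstein risk for estimating a population spectral distribution from $n$ observations in dimension $p$, when the population eigenvalues lie in $[0,1]$ and take at most $k$ distinct values. The result holds for all $n$, $p\geq3$ and $k$, and no separation of eigenvalues is assumed. One estimator, which does not use $k$, attains the rate under a fourth moment condition. The lower bound holds for Gaussian data. For unrestricted spectra the rate is $\sqrt{p/n}/\log p$ if $n\geq p$ and $\log(ep/n)/\log p$ if $n\leq p$. We also find the optimal rates near a fixed discrete distribution.
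\end{quotation}

\section{Introduction}

Consider i.i.d.\ centered observations $\x_1,\ldots,\x_n$ in $\mathbb R^p$ or $\mathbb C^p$ whose covariance matrix $\Sigma_p$ has eigenvalues $\sigma_1,\ldots,\sigma_p$. The object to be estimated is the {\em population spectral distribution} (PSD)
\[
H_p=\frac1p\sum_{i=1}^p\delta_{\sigma_i}.
\]
Errors are measured in the Wasserstein distance
\[
W(G,G')=\int\big|G((-\infty,x])-G'((-\infty,x])\big|\,dx.
\]
For two spectra, this is the mean absolute difference of the ordered eigenvalues. If $\Sigma_p$ is bounded, the sample eigenvalues have error $O(\sqrt{p/n})$, and they are inconsistent when $p$ is proportional to $n$.

Much of the work on this problem assumes that $p/n$ and $H_p$ converge. \cite{Kar08} and \cite{LW15} obtained consistent estimators by inverting the Mar\v{c}enko--Pastur equation. For a discrete limit with a known number $k$ of atoms, \cite{M08} used contour integrals around separated clusters of sample eigenvalues. \cite{BCY10} and \cite{YKN12} used moments and proved central limit theorems. \cite{LY14} combined the two approaches in a local moment estimator, and their main theorem is its strong consistency. These results for discrete PSDs concern one fixed limit, and they are not uniform as atoms approach each other or weights become small.

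The best uniform bound known to us is that of \cite{KV17}. For bounded spectra and $p\asymp n$ it is of order $\log\log p/\log p$. They also noted that a PSD with $k$ atoms can be estimated consistently if $n/p^{1-2/(2k-1)}\to\infty$. Their sample size lower bound, derived from \cite{LNW14}, concerns the estimation of a single moment. Rates for smooth functionals of $H_p$ are given by \cite{Kol24} and \cite{Dei25}. There has also been rapid progress on the spectrum of a quantum state, where the observation model is different; see \cite{PSTW26}, \cite{FOW26}, \cite{Wang26}, and the optimal bounds of \cite{BST26}.

The aim of this paper is to find the optimal rate for every sample size, dimension and number of atoms. Put
\begin{equation}\label{rate}
L=\frac{\log p}{\log\max\{e,\sqrt{p/n}\}},\qquad K_k=\min\{2k-1,L\},\qquad
\varepsilon_k=\sqrt{\frac pn}\;\frac{p^{-1/K_k}}{K_k}.
\end{equation}
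Theorems \ref{upper} and \ref{lower} show that {\em the minimax risk over PSDs on $[0,1]$ with at most $k$ atoms is of order $\varepsilon_k$}. The constants do not depend on $n$, $p$ or $k$, and a single estimator attains all these rates. For unrestricted spectra,
\[
\varepsilon_p\asymp\frac{\sqrt{p/n}}{\log p}\quad(n\geq p),\qquad\qquad
\varepsilon_p\asymp\frac{\log(ep/n)}{\log p}\quad(n\leq p).
\]
Thus the optimal rate is $1/\log p$ when $p\asymp n$, and the error bound of the sample eigenvalues can be improved by a factor $\log p$ however large $n$ is. For fixed $k$ and $p\to\infty$, the above condition of Kong and Valiant is necessary for uniform consistency. Theorem \ref{local} returns to the setting of \cite{LY14}. Near a fixed PSD with $k_0\leq k$ atoms, the optimal rate is $p^{-1/(2(k-k_0)+1)}$. These exponents parallel those of \cite{HK18} and \cite{WY20} for finite mixtures, with $1/p$ in place of $n^{-1/2}$.

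Our strategy is to estimate the Fourier transform of $H_p$ on the scale $\sqrt{p/n}$. This gives local information without dividing the sample eigenvalues into clusters. For the lower bound we move a spectrum along a path that essentially preserves its low order moments. An exact identity turns the first derivative along this path into a high order derivative along any one of many cycles, and averaging over the cycles makes it small.

Section 2 bounds $W$ in terms of Fourier transforms. Section 3 constructs the estimator and bounds its risk. Section 4 contains the lower bounds and the local rates, and Section 5 some remarks. A variance calculation is left to the Appendix.

\section{Fourier moments and the distance between two PSDs}

\subsection{Notation}

Throughout, $p\geq3$ and $n\geq1$. We fix $\kappa\geq2$, which will bound fourth moments, and put $A=22\kappa+2$. Unless stated otherwise, $C$ denotes constants depending only on $\kappa$. Write
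\[
s=\sqrt{p/n},\qquad r_k=p^{-1/K_k}/K_k,\qquad\text{so that}\quad\varepsilon_k=sr_k.
\]
We have $1\leq L\leq\log p\leq\sqrt p$. Also $L\leq4n$, because either $n\geq\sqrt p$, or $s>p^{1/4}$ and $L\leq4$. The function $p^{-1/K}/K$ increases for $K\leq\log p$, so
\[
1/p=r_1\leq r_2\leq\cdots,\qquad r_k=\frac1{L\max\{e,s\}}\quad\text{if }2k-1\geq L.
\]

Let $\G_k$ be the set of probability measures on $[0,1]$ with at most $k$ atoms, all weights being multiples of $1/p$. The {\em Fourier moments} of a measure $G$, and the norm in which we compare them, are
\[
\varphi_G(t)=\int e^{\ii tx/s}dG(x),\qquad
\|\psi\|_*^2=p^2\int_0^{\sqrt p}\frac{|\psi(t)|^2}{t^2}\,e^{-At}dt.
\]
Put $\delta(G,G')=\|\varphi_G-\varphi_{G'}\|_*$. In the rest of this section $G,G'\in\G_p$ are fixed, $\delta=\delta(G,G')$ and $\psi=\varphi_G-\varphi_{G'}$. We denote by $\nu$ the image of $G-G'$ under $x\mapsto x/s$. It is supported on $[0,1/s]$, and $\psi(t)=\int e^{\ii tx}d\nu(x)$.

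\subsection{Extrapolation to high frequencies}

The following lemma is an averaged form of the power sum method of \cite{Tur84}. Let $C_1=1+e^{(A+1)/2}$ and
\[
\Psi_M^2=\frac1M\int_{M/2}^M|\psi(t)|^2dt=\int_{1/2}^1|\psi(M\tau)|^2d\tau.
\]

\begin{lemma}\label{extra}
For all integers $M\geq1$ and $1\leq N\leq\sqrt p$,
\begin{equation}\label{eqextra}
\Psi_M\leq\frac\delta p\sum_{j=1}^N\frac{(C_1M)^j}{j!}+\frac{2(M/s)^{N+1}}{(N+1)!}.
\end{equation}
The last term can be omitted if $\nu$ has at most $N+1$ atoms.
\end{lemma}

\begin{proof}
Take $\tau\in[1/2,1]$ and real points $y_0,\ldots,y_N$. Put $z=e^{\ii\tau x}$ and $z_i=e^{\ii\tau y_i}$. Newton's interpolation formula reads
\[
z^M=\sum_{j=0}^Nh_{M-j}(z_0,\ldots,z_j)\prod_{i<j}(z-z_i)+h_{M-N-1}(z_0,\ldots,z_N,z)\prod_{i\leq N}(z-z_i),
\]
where $h_d$ is the complete homogeneous symmetric polynomial of degree $d$, and $h_d=0$ for $d<0$. In $j+1$ variables, $h_{M-j}$ is a sum of $\binom Mj$ monomials. We expand the products in the first sum and integrate against $\nu$. Since $\psi(0)=0$,
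\[
|\psi(M\tau)|\leq\sum_{j=1}^N\binom Mj\sum_{m=1}^j\binom jm|\psi(m\tau)|+\binom M{N+1}\int\prod_{i\leq N}|x-y_i|\,d|\nu|(x).
\]
The last integral is at most $2s^{-N-1}$ if all $y_i$ are zero. It vanishes if the $y_i$ include all atoms of $\nu$. For $1\leq m\leq\sqrt p$, the definition of $\delta$ gives $\Psi_m^2\leq me^{Am}\delta^2/p^2\leq e^{(A+1)m}\delta^2/p^2$. Taking $L^2$ norms in $\tau$ proves the lemma.
\end{proof}

\subsection{A comparison inequality}

The next bound gives the error term $\delta^2$ the coefficient of the {\em sparser} measure. This is what will make adaptation to $k$ possible.

\begin{proposition}\label{compare}
If $G\in\G_k$, $G'\in\G_l$ and $k\leq l$, then
\[
W(G,G')\leq Cs\,(r_l+r_k\delta^2).
\]
\end{proposition}

\begin{proof}
Let $D(x)=\nu((-\infty,x])$, $g=\operatorname{sign}D$ and $V=\int gD=W(G,G')/s$. The Fourier transform of $D$ satisfies $|\widehat D(t)|=|\psi(t)/t|$. Now $D$ vanishes outside $[0,1/s]$ and takes values in $p^{-1}\mathbb Z$. It is also nonincreasing between the rescaled atoms of $G$, so $g$ has total variation at most $4k+2$. Therefore
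\begin{equation}\label{gbounds}
\|g\|_2^2\leq\min\{pV,1/s\},\qquad|\widehat g(t)|\leq6k/|t|.
\end{equation}

Let $\phi$ be the probability density proportional to $(\sin(x/4)/x)^4$. Its Fourier transform is supported on $[-1,1]$. Put $\phi_\omega(x)=\omega\phi(\omega x)$ for $\omega>0$. From $\|D-D(\cdot-y)\|_1\leq2|y|$ we get $\|D-D*\phi_\omega\|_1\leq C/\omega$. Parseval's identity then gives
\[
V\leq\frac C\omega+\frac1\pi\int_0^\omega|\widehat g(t)|\,\frac{|\psi(t)|}t\,dt.
\]
Let $0<u\leq\sqrt p$. By \eqref{gbounds} and the Cauchy--Schwarz inequality, the contribution of $[0,u]$ is at most $\sqrt{pV}\,e^{Au/2}\delta/p\leq V/2+e^{Au}\delta^2/(2p)$. Hence
\begin{equation}\label{master}
V\leq\frac C\omega+\frac{e^{Au}\delta^2}p+T,\qquad T=\int_u^\omega|\widehat g(t)|\,\frac{|\psi(t)|}t\,dt,
\end{equation}
where $T=0$ if $\omega\leq u$. When $u=1$, the middle term is at most $Cr_k\delta^2$. If in addition $\omega$ is an integer power of two, then
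\begin{equation}\label{dyadic}
T\leq2\sum_{M=2,4,\ldots,\omega}\|\widehat g\|_{L^2[M/2,M]}\,M^{-1/2}\,\Psi_M.
\end{equation}
We distinguish four cases.

\medskip\noindent{\it Case 1: $l=1$.}
Here $|\psi(t)|=2|\sin(tV/2)|$. Integrating over $t\leq\min\{1,1/V\}$ shows that $\min\{V^2,V\}\leq C\delta^2/p^2$. So $V\leq C(1+\delta^2)/p$, as required.

\medskip\noindent{\it Case 2: $3\leq2l-1\leq L$.}
Put $a=2k-1$, $b=2l-1$, $N=(a+b)/2$ and $y=p^{1/b}$. Then $2\leq N\leq L$, $y\geq e$, $r_l=1/(by)$, and $\nu$ has at most $N+1$ atoms. Take $u=1$, and let $\omega$ be the power of two with $\omega\leq Ny/(2eC_1)<2\omega$. Since $N\geq b/2$, we have $1/\omega\leq Cr_l$.

By \eqref{gbounds} and \eqref{dyadic}, $T\leq12k\sum_M\Psi_M/M$. In \eqref{eqextra} the last term is absent, and the term $j=1$ is at most the term $j=2$. Summing the geometric series in $M$ gives
\[
T\leq\frac{48k\delta}{p\omega}\sum_{j=2}^N\frac{(C_1\omega)^j}{j!}
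\leq\frac{48k\delta}{p\omega}\Big(\frac ye\Big)^Ne^{N/2}
\leq Cr_l\,\frac{\delta y^N}p
\leq C\Big(r_l+\frac{r_ly^{2N}}{p^2}\,\delta^2\Big),
\]
where we used $ke^{-N/2}\leq1$. Finally,
\[
r_ly^{2N}p^{-2}=b^{-1}p^{(a-1)/b-1}\leq a^{-1}p^{-1/a}=r_k.
\]

\medskip\noindent{\it Case 3: $2l-1>L$ and $s\leq e$.}
Now $r_l=1/(e\log p)$. Take $\omega=(\log p)/(2A)$, so that $e^{A\omega}=\sqrt p$. If $k\geq2$, then $r_k\geq p^{-1/2}/3$, and \eqref{master} with $u=\omega$ gives the result. If $k=1$, take $u=1$. By \eqref{gbounds},
\[
T\leq6\int_1^\omega\frac{|\psi(t)|}{t^2}\,dt\leq6p^{-3/4}\delta\leq3\Big(p^{-1/2}+\frac{\delta^2}p\Big)\leq C(r_l+r_1\delta^2).
\]

\medskip\noindent{\it Case 4: $2l-1>L$ and $s>e$.}
Now $p=s^L$ and $r_l=1/(sL)$. Let $N=\lfloor L/(4+4C_1)\rfloor$. If $N=0$, then $V\leq1/s\leq Cr_l$. Otherwise take $u=1$, and let $\omega$ be the power of two with $\omega\leq Ns/(2e)<2\omega$. Again $1/\omega\leq Cr_l$. At $M=\omega$ the right side of \eqref{eqextra} is at most
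\[
\frac\delta p\,s^Ne^{C_1N}+2^{-N}\leq p^{-3/4}\delta+2^{-N}.
\]
For $M\leq\omega$ it is at most $M/\omega$ times this bound. We insert this in \eqref{dyadic} and use $\|g\|_2^2\leq1/s$ and $\omega\geq s/(4e)$:
\[
T\leq\frac{C}{\sqrt{s\omega}}\big(p^{-3/4}\delta+2^{-N}\big)
\leq\frac Cs\Big(\frac{\delta^2}p+p^{-1/2}+\frac1N\Big)\leq C(r_k\delta^2+r_l).\qedhere
\]
\end{proof}

\section{Estimation}

\subsection{Model and estimation strategy}

Let $\mathcal P_k$ be the class of laws of $\x_1$ for which $H_p\in\G_k$ and
\begin{equation}\label{model}
\Var(\x_1^*M\x_1)\leq\kappa\tr M^2\qquad\text{for every Hermitian matrix }M.
\end{equation}
The restriction of the spectrum to $[0,1]$ is a choice of scale, given an upper bound on $\|\Sigma_p\|$. The class $\mathcal P_p$ places no further condition on $H_p$. Condition \eqref{model} holds if $\x_1=\Sigma_p^{1/2}{\bf z}$, where ${\bf z}$ has independent standardized entries with $\E|z_i|^4\leq\kappa+1$. In particular, it holds for Gaussian data.

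With $(n)_j=n(n-1)\cdots(n-j+1)$, the $j$-th moment of $H_p$ has the unbiased estimator
\[
\widehat\gamma_j=\frac1{p\,(n)_j}\sum_{i_1,\ldots,i_j\ \rm distinct}\tr(\x_{i_1}\x_{i_1}^*\cdots\x_{i_j}\x_{i_j}^*),\qquad1\leq j\leq n.
\]
Statistics of this kind appear in \cite{LNW14} and \cite{KV17}. Our procedure has three steps:
\begin{itemize}
\item[1)] estimate the Fourier moments by $\widehat\varphi(t)=1+\sum_{j=1}^n(\ii t/s)^j\,\widehat\gamma_j/j!$;
\item[2)] for each $l\leq p$, let $\widehat H_l$ minimize $\Delta(G)=\|\widehat\varphi-\varphi_G\|_*$ over $G\in\G_l$;
\item[3)] let $\widehat k$ be the smallest minimizer of $r_l\{1+\Delta(\widehat H_l)^2\}$, and set $\widehat H=\widehat H_{\widehat k}$.
\end{itemize}
Measurable minimizers exist because $\G_l$ is compact and $\Delta$ is continuous in $G$ and in the data.

\subsection{Estimation of the Fourier moments}

We need a variance bound with sharp dependence on the degree. Write $\|f\|_\infty=\sup_{[0,1]}|f|$.

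\begin{lemma}\label{variance}
Let $X_1,\ldots,X_m$ be independent random Hermitian $p\times p$ matrices with mean $\Sigma$, where $0\leq\Sigma\leq I$. Suppose that $\Var\{\tr(MX_i)\}\leq v\tr M^2$ for all Hermitian $M$. For a complex polynomial $f(x)=\sum_{j=0}^mf_jx^j$, put
\[
T_f=pf_0+\sum_{j=1}^m\frac{f_j}{(m)_j}\sum_{i_1,\ldots,i_j\ \rm distinct}\tr(X_{i_1}\cdots X_{i_j}).
\]
Then $\E T_f=\tr f(\Sigma)$ and
\[
\E|T_f-\E T_f|^2\leq\sum_{r=1}^m\binom{p+r-1}r\frac{v^r\,\|f^{(r)}\|_\infty^2}{(m)_r\,(r-1)!}.
\]
\end{lemma}

The proof is in the Appendix. We shall also use the elementary inequalities $(m)_r\geq(m/e)^r$ for $r\leq m$, and $m!\geq m^{m/2}$.

\begin{theorem}\label{fourier}
For every law in $\mathcal P_p$, $\E\,\Delta(H_p)^2\leq C$.
\end{theorem}

\begin{proof}
Let $0<t\leq\sqrt p$, so that $\xi=t/s\leq\sqrt n$. Put $f(x)=\sum_{j=0}^n(\ii\xi x)^j/j!$. Then $p\widehat\varphi(t)=T_f$, with $m=n$, $X_i=\x_i\x_i^*$ and $v=\kappa$. By Taylor's formula,
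\[
|\E\widehat\varphi(t)-\varphi_{H_p}(t)|\leq\frac{\xi^{n+1}}{(n+1)!}\leq\frac{t^2}p\,\frac{n^{(n+1)/2}}{(n+1)!}\leq\frac{t^2}p.
\]
For $1\leq r\leq n$ and $q=n-r+1$, the same formula gives
\[
\|f^{(r)}\|_\infty\leq\xi^r\Big(1+\frac{\xi^q}{q!}\Big)\leq\xi^r\{1+(n/q)^{q/2}\}\leq\xi^r(1+e^{(r-1)/2})\leq(2\xi)^r.
\]
Put $y=4e\kappa t^2/p$ and $u=(1+t)/(2p)\leq1/2$. The negative binomial series shows that $\binom{p+r-1}r\leq(1-u)^{-p}u^{-r}\leq e^{1+t}u^{-r}$. By Lemma \ref{variance},
\[
p^2\,\E|\widehat\varphi(t)-\E\widehat\varphi(t)|^2\leq\sum_{r\geq1}\binom{p+r-1}r\frac{y^r}{(r-1)!}
\leq e^{1+t}\,\frac yu\,e^{y/u}\leq8e^2\kappa\,t^2e^{(22\kappa+1)t},
\]
because $y/u=8e\kappa t^2/(1+t)$. Hence $p^2\E|\widehat\varphi(t)-\varphi_{H_p}(t)|^2\leq Ct^2e^{(A-1)t}$. Integration against $t^{-2}e^{-At}$ completes the proof.
\end{proof}

\subsection{Estimation of $H_p$}

\begin{theorem}\label{upper}
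For all $p\geq3$, $n\geq1$ and $1\leq k\leq p$,
\[
\sup_{\mathcal P_k}\E\,W(\widehat H,H_p)\leq C\varepsilon_k,
\]
where $C$ depends only on $\kappa$.
\end{theorem}

\begin{proof}
Put $Z=\Delta(H_p)$. Since $H_p\in\G_k$, the definition of $\widehat H$ gives
\begin{equation}\label{select}
r_{\widehat k}\{1+\Delta(\widehat H)^2\}\leq r_k(1+Z^2).
\end{equation}
Also $\delta(\widehat H,H_p)\leq Z+\Delta(\widehat H)$. By Proposition \ref{compare},
\[
W(\widehat H,H_p)\leq Cs\Big[r_k+r_{\widehat k}+2\min\{r_k,r_{\widehat k}\}\{Z^2+\Delta(\widehat H)^2\}\Big]\leq4Csr_k(1+Z^2).
\]
The result follows from Theorem \ref{fourier}.
\end{proof}

\subsection{A polynomial-time variant}

We do not claim that $\widehat H$ can be computed quickly. For unrestricted spectra and $n=O(p)$, however, the same rate is available in polynomial time. We combine the linear program of \cite{KV17} with the subset recursion used in color-coding \citep{AYZ95}.

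\begin{proposition}\label{fast}
Suppose $p/n\geq c_0>0$. There is an estimator, requiring polynomially many arithmetic operations and one linear program of polynomial size, whose risk over $\mathcal P_p$ is at most $C(\kappa,c_0)\,\varepsilon_p$.
\end{proposition}

\begin{proof}
Here $\varepsilon_p\asymp1/L$. Let $m=\lfloor L/B\rfloor$, where $B\geq4$ is a large constant. Then $m\leq n$. We may assume $m\geq1$, since the loss is at most one. Let $X_1,\ldots,X_m$ be the sample covariance matrices of disjoint blocks of $\lfloor n/m\rfloor$ observations. Lemma \ref{variance} applies with $v=2\kappa m/n$.

For $j\leq m$ put $\widetilde\gamma_j=T_f/p$ with $f(x)=x^j$. Using $\|f^{(r)}\|_\infty\leq2^jr!$ and $\binom{p+r-1}r\leq(2p)^r/r!$, we get
\[
\Var(p\widetilde\gamma_j)\leq4^j\sum_{r\leq j}r(4e\kappa s^2)^r\leq(C\max\{e,s\})^{2j}.
\]
These statistics are computed from $M_\emptyset=I$ and $M_J=\sum_{i\in J}M_{J\setminus\{i\}}X_i$, as $J$ runs over the $2^m\leq p$ subsets of $\{1,\ldots,m\}$. Indeed $p(m)_j\widetilde\gamma_j=\sum_{|J|=j}\tr M_J$.

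Let $\widetilde H$ minimize $\sum_{j\leq m}|\int x^jdG-\widetilde\gamma_j|$ over probability measures $G$ on $\{0,1/p,\ldots,1\}$. Rounding $H_p$ to this grid changes its $j$-th moment by at most $j/p$. By Proposition 1 of \cite{KV17}, two distributions on $[-1,1]$ whose vectors of first $m$ moments are at Euclidean distance $\eta$ satisfy $W\leq C/m+C3^m\eta$. Thus
\[
\E\,W(\widetilde H,H_p)\leq C/m+(C\max\{e,s\})^m/p.
\]
For large $B$ the last term is at most $p^{-1/2}\leq1/L$.
\end{proof}

\section{Optimality}

\subsection{Two indistinguishable spectra}

In this subsection and the next, the data are real Gaussian and all constants are absolute. For a positive definite $\Sigma$, let $\overline P_\Sigma$ be the law of the sample when the covariance matrix is $O\Sigma O^T$ and $O$ is a Haar distributed orthogonal matrix.

Let $K$ be odd with $K\leq q\leq p$, let $0<h\leq a/2$, and put $m=\lfloor q/K\rfloor\geq q/(2K)$. Define
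\[
b_j(\theta)=a+h\cos\frac{\theta+2\pi j}K,\qquad j=0,\ldots,K-1,\quad0\leq\theta\leq\pi.
\]
Let $\Sigma_\theta$ be diagonal, with $b_j(\theta)$ repeated $m$ times for each $j\geq1$ and $b_0(\theta)$ repeated $m'=q-m(K-1)\geq m$ times. Its other $p-q$ diagonal entries are fixed positive numbers.

At each of $\theta=0$ and $\theta=\pi$, the $b_j$ take $(K+1)/2$ distinct values. As $\theta$ varies, they move monotonically across $K$ intervals that partition $[a-h,a+h]$. So the PSDs $H^{(0)}$ and $H^{(\pi)}$ of $\Sigma_0$ and $\Sigma_\pi$ satisfy
\begin{equation}\label{separation}
W(H^{(0)},H^{(\pi)})\geq\frac{2hm}p\geq\frac{hq}{Kp}.
\end{equation}
Chebyshev constructions of spectra with matching moments were used by \cite{KV17}. Interpolation along moment-preserving paths was used, for other observation models, by \cite{Yang26} and \cite{Liu26}. Our estimate along the path rests on the identity \eqref{cycle} below.

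\begin{proposition}\label{tv}
Suppose $K\leq6n$, and put $\lambda=(h/a)\sqrt{n/q}$. Then
\[
\|\overline P_{\Sigma_0}-\overline P_{\Sigma_\pi}\|_{\rm TV}\leq q(C\lambda)^K+C\lambda.
\]
\end{proposition}

\begin{proof}
Averaging a test over rotations, it suffices to bound $|\Phi(\Sigma_0)-\Phi(\Sigma_\pi)|$ for $\Phi(\Sigma)=\E_\Sigma\phi$, where $0\leq\phi\leq1$ is a rotation invariant function of the sample. The function $\Phi$ is smooth on positive definite matrices, and $\Phi(O\Sigma O^T)=\Phi(\Sigma)$.

Fix $\theta\in(0,\pi)$, so that the $b_j$ are distinct. By permutation invariance, $\partial\Phi/\partial\Sigma_{\alpha\alpha}$ at $\Sigma_\theta$ has the same value $g_j$ for all indices $\alpha$ in the $j$-th group. With dots denoting derivatives in $\theta$,
\begin{equation}\label{deriv}
\frac d{d\theta}\Phi(\Sigma_\theta)=m\sum_{j=0}^{K-1}g_j\dot b_j+(m'-m)g_0\dot b_0.
\end{equation}
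The Fisher information for the common variance of group $0$ is $nm'/(2b_0^2)$. The Cauchy--Schwarz inequality therefore gives $m'|g_0|\leq\sqrt{2nm'}/a$. If $K=1$, this bounds \eqref{deriv} by $2q\lambda$ and we are done.

Let $K\geq3$. We have $m'-m<K$, $|g_0|\leq(2/a)\sqrt{nK/q}$ and $|\dot b_0|\leq\pi h/K^2$. So the last term in \eqref{deriv} is at most $2\pi\lambda$ in absolute value. To handle the first term, let $\mathsf T_K$ be the Chebyshev polynomial and put
\[
Q(z)=\prod_j(z-b_j)=2(h/2)^K\{\mathsf T_K((z-a)/h)-\cos\theta\},\qquad\Gamma=2\sum_j\frac{g_j}{Q'(b_j)}.
\]
Differentiating $Q(b_j)=0$ in $\theta$ shows that
\begin{equation}\label{flow}
\sum_jg_j\dot b_j=-(h/2)^K\,\Gamma\sin\theta.
\end{equation}

\medskip\noindent{\it Step 1: $\Gamma$ is a derivative of order $K$.}
Choose one index from each group, and join these $K$ indices by an undirected cycle $\gamma$. For its $i$-th edge $\{\alpha,\beta\}$, let $E_i$ be the matrix with ones in positions $(\alpha,\beta)$ and $(\beta,\alpha)$ and zeros elsewhere. We claim that
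\begin{equation}\label{cycle}
\frac{\partial^K}{\partial t_1\cdots\partial t_K}\Phi\Big(\Sigma_\theta+\sum_it_iE_i\Big)\Big|_{t=0}=\Gamma.
\end{equation}
Only a $K\times K$ block is perturbed. Its characteristic polynomial is
\[
Q(z)+R(z;t_1^2,\ldots,t_K^2)-2t_1\cdots t_K,
\]
where $R$ is a polynomial with $R(z;0)=0$. This is because a contributing permutation either consists of fixed points and transpositions, or traverses $\gamma$ in one of its two directions. The roots of $Q$ are simple. Hence the function differentiated in \eqref{cycle} equals $F(t_1^2,\ldots,t_K^2,t_1\cdots t_K)$, with $F$ smooth near zero. Its mixed derivative is the derivative of $F$ in the last argument. The roots of $Q(z)-2y$ move with velocities $2/Q'(b_j)$ at $y=0$, which proves \eqref{cycle}.

\medskip\noindent{\it Step 2: averaging over cycles.}
Using $m$ indices from each group, we obtain
\[
\mathcal N=m^K(K-1)!/2\geq(q/(4e))^K
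\]
cycles. Let $f$ be the density of the sample $(x_{i\alpha})$, $i\leq n$, $\alpha\leq p$. By the heat equation, differentiating $f$ in the covariance direction of the edge $\{\alpha,\beta\}$ amounts to applying $\sum_{i=1}^n\partial_{i\alpha}\partial_{i\beta}$, where $\partial_{i\alpha}=\partial/\partial x_{i\alpha}$. Summing \eqref{cycle} over the cycles gives
\[
\mathcal N\Gamma=\E_{\Sigma_\theta}\Big[\phi\,\frac{P(\partial)f}f\Big],\qquad
P(u)=\sum_\gamma\prod_{\{\alpha,\beta\}\in\gamma}\sum_{i=1}^nu_{i\alpha}u_{i\beta}=\sum_\mu P_\mu u^\mu.
\]
As $\Sigma_\theta$ is diagonal, the Hermite polynomials $\partial^\mu f/f$ are orthogonal, with squared norms $\mu!\prod_{i,\alpha}(\Sigma_\theta)_{\alpha\alpha}^{-\mu_{i\alpha}}$. Each monomial of $P$ has degree two in each of $K$ columns, so its squared norm is at most $2^K(2/a)^{2K}$. Thus
\[
\mathcal N^2\Gamma^2\leq(8/a^2)^K\sum_\mu P_\mu^2.
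\]

A {\em labelled cycle} is a cycle with a row index $i\leq n$ attached to each edge. The sum $\sum_\mu P_\mu^2$ counts ordered pairs of labelled cycles that produce the same monomial. Fix the first one, and suppose it uses label $i$ on $d_i$ edges. The second is obtained by pairing the $2K$ factors of the monomial so that paired factors have the same row index. This can be done in $\prod_i(2d_i-1)!!=\E\prod_i\zeta_i^{2d_i}$ ways, where the $\zeta_i$ are independent standard normal variables. Summing over the first labelled cycle,
\[
\sum_\mu P_\mu^2\leq\mathcal N\,\E\Big(\sum_{i=1}^n\zeta_i^2\Big)^K\leq\mathcal N(n+2K)^K\leq\mathcal N(13n)^K.
\]
It follows that $|\Gamma|\leq\{Cn/(a^2q)\}^{K/2}$. By \eqref{flow}, the first term in \eqref{deriv} is at most $q(C\lambda)^K$ in absolute value. Integrating over $\theta$ completes the proof.
\end{proof}

\subsection{The minimax lower bound}

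\begin{theorem}\label{lower}
There is an absolute constant $C$ such that, for all $p\geq3$, $n\geq1$, $1\leq k\leq p$ and every estimator $\widetilde H$,
\[
\sup\E\,W(\widetilde H,H_p)\geq\varepsilon_k/C,
\]
where the supremum is over the real Gaussian laws in $\mathcal P_k$.
\end{theorem}

\begin{proof}
Let $K$ be the smallest odd integer with $K\geq K_k$. Then $K\leq2k-1$, and $K<K_k+2$ implies $K\leq\min\{p,6n,3K_k\}$. Take $q=p$, $a=1/2$ and $h=\eta sp^{-1/K_k}$, where $\eta\leq1/4$ is a small constant. Since $sp^{-1/L}\leq1$, we have $h\leq1/4$. So $H^{(0)}$ and $H^{(\pi)}$ belong to $\G_k$.

Here $\lambda=2\eta p^{-1/K_k}$. For small $\eta$, Proposition \ref{tv} bounds the total variation distance by $1/2$. By the triangle inequality, the average risks under $\overline P_{\Sigma_0}$ and $\overline P_{\Sigma_\pi}$ add up to at least
\[
W(H^{(0)},H^{(\pi)})\big(1-\|\overline P_{\Sigma_0}-\overline P_{\Sigma_\pi}\|_{\rm TV}\big).
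\]
By \eqref{separation}, this is at least $h/(2K)\geq\eta\varepsilon_k/6$.
\end{proof}

The theorem also holds for complex Gaussian data. For real $\Sigma_p$ such a sample is equivalent to $2n$ real observations, and this only multiplies $\lambda$ by $\sqrt2$.

\subsection{Rates near a fixed discrete PSD}

We now turn to the model of \cite{LY14}. Let $p/n\to c\in(0,\infty)$, and fix
\[
H=w_1\delta_{a_1}+\cdots+w_{k_0}\delta_{a_{k_0}},\qquad0<a_1<\cdots<a_{k_0}<1,\quad w_i>0,
\]
and an integer $k\geq k_0$. Constants may now depend on $H$, $k$, $c$ and $\kappa$. Let $\rho$ be a quarter of the smallest gap between the $a_i$, with $\rho=1$ if $k_0=1$. Put $\eta_0=\rho\min_iw_i/3$. The next lemma uses the Newton interpolation argument of \cite{WY20}.

\begin{lemma}\label{loccomp}
Let $G\in\G_k$, $G'\in\G_l$, $l\leq k$ and $\delta=\delta(G,G')$. Then $W(G,G')^{2k-1}\leq C\delta/p$. If moreover $W(G,H)\leq\eta_0$, then $\delta/p\geq1/C$ when $l<k_0$, and
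\[
W(G,G')^{k+l-2k_0+1}\leq C\delta/p\qquad\text{when }l\geq k_0.
\]
\end{lemma}

\begin{proof}
Let $x_0<\cdots<x_N$ be the atoms of $G$ and $G'$, so that $N<2k$. The function $\psi=\varphi_G-\varphi_{G'}$ solves the differential equation $\prod_j(d/dt-\ii x_j/s)\psi=0$. The coefficients of this equation range over a compact set, and nonzero initial data give a solution with nonzero norm in $L^2[0,1]$. By compactness, $\max_{j\leq N}|\psi^{(j)}(0)|\leq C\|\psi\|_{L^2[0,1]}\leq C\delta/p$. So the first $N$ moments of $G$ and $G'$ differ by at most $C\delta/p$.

Suppose that an integer $1\leq J\leq2k-1$ has the property
\begin{equation}\label{spread}
x_v-x_u>\rho\quad\text{whenever }v-u>J.
\end{equation}
Fix $j<N$. Let $\chi$ be the indicator of $(-\infty,x_j]$, and put $\ell=x_{j+1}-x_j$ and $D_j=\int\chi\,d(G-G')$. For $v>u$, the divided difference $\chi[x_u,\ldots,x_v]$ vanishes unless $u\leq j<v$, and in that case $x_v-x_u\geq\ell$. By induction on $v-u$,
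\[
|\chi[x_u,\ldots,x_v]|\leq2^{v-u}\,\ell^{-\min\{v-u,J\}}\rho^{-(v-u-J)_+}\leq C\ell^{-J}.
\]
Integrating the Newton interpolant of $\chi$ against $G-G'$ gives $|D_j|\leq C\ell^{-J}\delta/p$. Since $|D_j|\leq1$, we get $(|D_j|\ell)^J\leq C\delta/p$. Summing the terms $|D_j|\ell$ over $j$ yields $W(G,G')^J\leq C\delta/p$. Property \eqref{spread} is vacuous for $J=2k-1$, which proves the first assertion.

Now let $W(G,H)\leq\eta_0$. If $W(G,G')>\eta_0$, the first assertion gives $\delta/p\geq1/C$, and both remaining claims follow because $W\leq1$. Otherwise, each of $G$ and $G'$ has an atom within $\rho$ of every $a_i$, so $l\geq k_0$. An interval of length $\rho$ meets at most one of these neighborhoods. It therefore contains at most $(k-k_0+1)+(l-k_0+1)$ of the points $x_j$. Thus \eqref{spread} holds with $J=k+l-2k_0+1$.
\end{proof}

\begin{theorem}\label{local}
Let $d=2(k-k_0)+1$ and $0<\eta\leq\eta_0$. Let $\mathcal P_k(\eta)$ consist of the laws in $\mathcal P_k$ with $W(H_p,H)\leq\eta$.
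\begin{itemize}
\item[(i)] For large $n$, the minimax risk over $\mathcal P_k(\eta)$ is of order $p^{-1/d}$, and $\widehat H_k$ attains this order.
\item[(ii)] Uniformly over $\mathcal P_k(\eta)$, $\Pr(k_0\leq\widehat k\leq k)\to1$ and $W(\widehat H,H_p)=O_P(p^{-1/d})$.
\item[(iii)] For any sequence of laws in $\mathcal P_p$ with $H_p\to H$ weakly, the atoms and weights of $\widehat H_{k_0}$ converge almost surely to those of $H$.
\end{itemize}
\end{theorem}

\begin{proof}
Write $Z=\Delta(H_p)$, so that $\E Z^2\leq C$ by Theorem \ref{fourier}.

(i) We have $\delta(\widehat H_k,H_p)\leq2Z$. Lemma \ref{loccomp} gives $W(\widehat H_k,H_p)\leq C(Z/p)^{1/d}$, and the upper bound follows. For the lower bound, round the weights of $H$ to multiples of $1/p$, and let $q\asymp p$ be the resulting multiplicity of $a_1$. Apply the construction of Section 4.1 to these $q$ eigenvalues, with $a=a_1$, $K=d$ and $h$ a small multiple of $p^{-1/d}$. For large $n$, both endpoint PSDs lie in $\G_k$ and within $\eta$ of $H$. Proposition \ref{tv} and \eqref{separation} give the bound as in Theorem \ref{lower}.

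(ii) For large $n$, $r_l=p^{-1/(2l-1)}/(2l-1)$ for all $l\leq k+1$. So $r_{k+1}/r_k\to\infty$, and \eqref{select} gives $\Pr(\widehat k>k)\to0$. On the event $\widehat k=l\leq k$, \eqref{select} also gives
\[
\delta(\widehat H,H_p)\leq C(1+Z)p^\beta,\qquad\beta=\frac{k-l}{(2l-1)(2k-1)}\leq\min\Big\{\frac12,\frac{k-l}d\Big\}.
\]
By Lemma \ref{loccomp}, $\Pr(\widehat k<k_0)\to0$. For $l\geq k_0$, the exponent in that lemma is $J=d-(k-l)$, and $1-\beta\geq J/d$. Hence $W(\widehat H,H_p)^J\leq C(1+Z)p^{-J/d}$.

(iii) By Chebyshev's inequality and the Borel--Cantelli lemma, $Z/p\to0$ almost surely. Choose $G_p\in\G_{k_0}$ converging to $H$. From $|\varphi_G(t)-\varphi_{G'}(t)|\leq tW(G,G')/s$ we get $\delta(H_p,G_p)=o(p)$. So, almost surely, $\Delta(\widehat H_{k_0})\leq\Delta(G_p)=o(p)$. The first assertion of Lemma \ref{loccomp} shows that $\widehat H_{k_0}\to H$. Since $\widehat H_{k_0}$ has at most $k_0$ atoms, its atoms and weights converge.
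\end{proof}

Part (iii) is the conclusion of Theorem 4 of \cite{LY14}, for the present estimator and under our conditions. Their proof relies on \cite{BS98}, which also requires fourth moments and a bounded spectrum. For $k=k_0$, parts (i) and (ii) show that the order $1/p$ is optimal and is reached without knowing $k_0$.

\section{Conclusions and remarks}

The minimax risk for estimating a bounded PSD with at most $k$ atoms is of the order \eqref{rate} over the whole range of $n$, $p$ and $k$. While $2k-1\leq L$, each additional atom lowers the exponent of $p$. Beyond that point, a bound on the number of atoms does not improve the rate.

The estimator needs no separation of clusters, no lower bound on the weights and no knowledge of $k$. It does use upper bounds on $\|\Sigma_p\|$ and on the fourth moments. We have not determined the sharp constants. We also do not know whether all the rates can be attained in polynomial time; Proposition \ref{fast} settles this only for unrestricted spectra with $n=O(p)$.

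\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}
\section*{Appendix: Calculation of the variance in Lemma \ref{variance}}

We use the Hoeffding decomposition. A related reduction of variances to matrix derivatives is used by \cite{BST26} in the quantum setting.

The assumptions are unitarily invariant, so we may take $\Sigma={\rm diag}(\sigma_1,\ldots,\sigma_p)$. Write $X_i=\Sigma+Y_i$ and collect the terms of $T_f$ with exactly $r$ factors $Y_i$. The monomial $x^j$ contributes
\[
\frac1{(m)_r}\sum_{i_1,\ldots,i_r\ \rm distinct}\ \sum_{d_0+\cdots+d_r=j-r}\tr(\Sigma^{d_0}Y_{i_1}\Sigma^{d_1}\cdots Y_{i_r}\Sigma^{d_r}).
\]
The $r$-th divided difference of $x^j$ is $h_{j-r}$. Therefore
\begin{equation}\label{hoeffding}
T_f=\tr f(\Sigma)+\sum_{r=1}^m\frac1{(m)_r}\sum_{|I|=r}U_I,
\end{equation}
where $I\subset\{1,\ldots,m\}$ and
\[
U_I=\sum_{(i_1,\ldots,i_r)}\ \sum_{\alpha\in\{1,\ldots,p\}^r}f[\sigma_{\alpha_1},\ldots,\sigma_{\alpha_r},\sigma_{\alpha_1}]\,(Y_{i_1})_{\alpha_1\alpha_2}\cdots(Y_{i_r})_{\alpha_r\alpha_1},
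\]
the first sum being over all orderings of $I$. The $U_I$ are centered and mutually orthogonal. By the Hermite--Genocchi formula, the divided differences have modulus at most $\|f^{(r)}\|_\infty/r!$.

Splitting a complex matrix $M$ into Hermitian and anti-Hermitian parts gives $\E|\tr(MY_i)|^2\leq v\tr MM^*$. So the covariance operator of the array of entries of $Y_i$ has norm at most $v$. By independence, that of $\bigotimes_{i\in I}Y_i$ has norm at most $v^r$. Consequently $\E|U_I|^2$ is at most $v^r$ times the sum of the squared moduli of the coefficients of the multilinear form $U_I$.

An ordering of $I$ consists of a first element and a cyclic permutation $\pi$ of $I$ of length $r$. The coefficient of $\prod_{i\in I}(Y_i)_{\beta_i\beta_i'}$ in $U_I$ therefore has modulus at most
\[
\frac{\|f^{(r)}\|_\infty}{(r-1)!}\,N(\beta,\beta'),\qquad N(\beta,\beta')=\#\{\pi:\ \beta'=\beta\circ\pi\}.
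\]
Let ${\rm cyc}$ denote the number of cycles of a permutation. The sum of $p^{\rm cyc}$ over all permutations of $I$ is $p(p+1)\cdots(p+r-1)$. Hence
\[
\sum_{\beta,\beta'}N(\beta,\beta')^2=\sum_{\pi,\pi'}p^{{\rm cyc}(\pi'\pi^{-1})}\leq(r-1)!\;p(p+1)\cdots(p+r-1),
\]
and so
\[
\E|U_I|^2\leq v^r\|f^{(r)}\|_\infty^2\,\frac{p(p+1)\cdots(p+r-1)}{(r-1)!}.
\]
There are $(m)_r/r!$ sets $I$ of size $r$. The lemma now follows from \eqref{hoeffding}. \qed

\end{document}
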